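\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\AT}{\mathcal{AT}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hD}{\widehat{\Delta}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}

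\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Integral stable motivic stems in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a power of a prime $p$. We show that the stable motivic stem $\pi_{n,0}(\F_q)$ is isomorphic to $(\pi_n^s\oplus\pi_{n+1}^s)[p^{-1}]$ for every $n\geq1$, and we describe $\pi_{s,w}(\F_q)$ in all bidegrees by means of an Adams operation on complex cobordism. For an arbitrary field $k$ of characteristic $p$ and $s>w$, we prove that the torsion subgroup of $\pi_{s,w}(k)$ is a tensor product of the stems of the finite fields with the Milnor--Witt $K$-theory of $k$. The quotient by the torsion is a rational motivic cohomology group. These results concern the uncompleted groups and need no hypothesis on roots of unity or cohomological dimension.
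\end{abstract}

\maketitle

\section{Introduction}

The stable motivic stems $\pi_{s,w}(k)=[\Sigma^{s,w}\unit,\unit]$ of a field $k$ depend both on the topological stems $\pi_n^s$ and on the arithmetic of $k$. One would like to separate the two contributions. Morel showed that $\pi_{s,w}(k)$ vanishes for $s<w$ and that $\pi_{-n,-n}(k)$ is the Milnor--Witt $K$-group $K_n^{MW}(k)$ \cite{Morel}. R\"ondigs, Spitzweck and {\O}stv{\ae}r computed the line $s=w+1$ away from the characteristic \cite{RSO}, and Levine proved $\pi_{n,0}(\C)\cong\pi_n^s$ \cite{LevineComp}.

Wilson and {\O}stv{\ae}r studied finite fields with the motivic Adams spectral sequence. Their main calculation \cite[Theorem 1.3]{WO} is
\[
\pi_{n,0}(\F_q)[p^{-1}]\cong(\pi_n^s\oplus\pi_{n+1}^s)[p^{-1}]\qquad\text{for }0\leq n\leq18,
\]
where $p$ is the characteristic. For $n=19,20$ they reported that this formula fails when $q\equiv1\bmod4$, and they left the case $q\equiv3\bmod4$ open.

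Much has since been learned about the completed sphere. Over $\C$ it has a topological model, due to Gheorghe, Isaksen, Krause and Ricka \cite{GIKR} and Pstr\k{a}gowski \cite{Pst}. For $\ell\neq p$, Bachmann, Burklund and Xu reconstruct the completed cellular category of a field of small cohomological dimension from its Galois group \cite{BBX}. They deduce that the $(\ell,\eta)$-completed stems of a field containing all $\ell$-power roots of unity are a completed tensor product of the stems of $\C$ with $K_*^{MW}(k)$, and they give a more involved description for a larger class of fields. Bachmann and Hopkins recently proved the Hopkins--Morel equivalence at the characteristic and obtained a tensor product formula for the $p$-completed stems \cite{BH}. In this paper we treat the stems themselves, over every field of positive characteristic.

Our first result removes the bound on $n$, and also the localization on the left-hand side, from the theorem of Wilson and {\O}stv{\ae}r.

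\begin{theorem}\label{thm:zero}
For every finite field $\F_q$ of characteristic $p$ and every $n\geq1$, there is an isomorphism
\[
\pi_{n,0}(\F_q)\cong(\pi_n^s\oplus\pi_{n+1}^s)[p^{-1}].
\]
\end{theorem}
\begin{proof}
Combine theorem \ref{thm:finite} below with proposition \ref{prop:theta}(a).
\end{proof}

This answers the question for $q\equiv3\bmod4$. It also shows that the groups stated in \cite{WO} for $n=19,20$ are incorrect; remark \ref{rem:19} locates the error.

To describe the other weights, write $\Ext^{f,t}$ for $\Ext^{f,t}_{\MU_*\MU}(\MU_*,\MU_*)$ and put
\[
F^w=\lim_{\bullet}\ \tau_{\geq2w}\bigl(\MU[p^{-1}]^{\wedge\bullet+1}\bigr).
\]
After completion at a prime $\ell\neq p$, this is the topological model for the weight $w$ stems over $\C$. The Adams operation $\psi^q$ acts on $\pi_{2w}$ by $q^w$, so $\psi^q-q^w$ lifts canonically to a map $\theta\colon F^w\to F^{w+1}$; see definition \ref{def:theta}.

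\begin{theorem}\label{thm:finite}
For all $(s,w)\neq(0,0)$ the group $\pi_{s,w}(\F_q)$ is finite, and
\[
\pi_{s,w}(\F_q)\cong\pi_s\fib\bigl(\theta\colon F^w\to F^{w+1}\bigr)\oplus\Ext^{2w-s,2w}_{(p)}.
\]
\end{theorem}
\begin{proof}
Propositions \ref{prop:elladic} and \ref{prop:padic} compute the completions, and proposition \ref{prop:integral} compares them with the integral groups.
\end{proof}

\begin{corollary}\label{cor:moore}
If $w\neq0$ and $s\geq2w$, then $\pi_{s,w}(\F_q)\cong\pi_{s+1}\bigl(\bbS/(q^{|w|}-1)\bigr)$, where $\bbS/m$ is the topological mod $m$ Moore spectrum.
\end{corollary}
\begin{proof}
The $\Ext$ term vanishes in this range, and proposition \ref{prop:theta}(b) applies.
\end{proof}

After $\ell$-completion, theorem \ref{thm:finite} is an explicit form of the reconstruction in \cite{BBX} for a procyclic Galois group, and we follow the strategy of that paper. After $p$-completion it is a case of \cite{BH}. Our main result is that the finite fields govern all other fields of characteristic $p$.

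\begin{definition}\label{def:T}
Let $k$ be a field of characteristic $p$ and write $k_q=k\otimes_{\F_p}\F_q$. Let $T_{s,w}(k)$ be the quotient of
\[
\bigoplus_{q=p^\nu}\ \bigoplus_{n\in\Z}\ \pi_{s+n,w+n}(\F_q)\otimes K_n^{MW}(k_q)
\]
by the relations
\[
xc\otimes\alpha=x\otimes c\alpha,\qquad\tr(x)\otimes\alpha=x\otimes\res(\alpha),\qquad\res(x)\otimes\alpha=x\otimes\tr(\alpha).
\]
Here $c\in K_*^{MW}(\F_q)$, and $\res$ and $\tr$ are restriction and transfer along any homomorphism of finite fields. The rule $x\otimes\alpha\mapsto\tr_{k_q/k}(x\alpha)$ defines a map $T_{s,w}(k)\to\pi_{s,w}(k)$.
\end{definition}

\begin{theorem}\label{thm:main}
For every field $k$ of characteristic $p>0$ and all $s>w$, there is a natural exact sequence
\[
0\to T_{s,w}(k)\to\pi_{s,w}(k)\to H^{-s}(k;\Q(-w))\to0,
\]
and $T_{s,w}(k)$ is the torsion subgroup of $\pi_{s,w}(k)$. In particular, $T_{s,w}(k)\cong\pi_{s,w}(k)$ when $w\geq-1$.
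\end{theorem}
\begin{proof}
For finitely generated $k$ this is proposition \ref{prop:sequence}. All three terms commute with filtered unions of fields.
\end{proof}

\begin{corollary}
If $k$ contains $\Fbar$ and $s>w$, then the torsion subgroup of $\pi_{s,w}(k)$ is the part of $\pi_{**}(\Fbar)\otimes_{K_*^{MW}(\Fbar)}K_*^{MW}(k)$ in bidegree $(s,w)$.
\end{corollary}
\begin{proof}
In this case $K_*^{MW}(k_q)=K_*^{MW}(\Fbar\otimes\F_q)\otimes_{K_*^{MW}(\Fbar)}K_*^{MW}(k)$, compatibly with restrictions and transfers. Moreover $T_{**}(\Fbar)=\pi_{**}(\Fbar)$, by the theorem for $s>w$ and by the relations for $s=w$.
\end{proof}

The corollary is an uncompleted form of the tensor product formulas of \cite{BBX} and \cite{BH}. Theorem \ref{thm:main} needs no assumption on $k$; for example, it describes the two-primary stems of fields in which $-1$ is not a square. An early instance of such a description is Kahn's construction of classes in algebraic $K$-theory from Galois cohomology \cite{KahnLQ}.

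The proof of theorem \ref{thm:main} has two ingredients. The first is a vanishing line for $\unit/\ell$ which is uniform in the weight (section \ref{sec:vanishing}). The second is that $K_n^M(k\otimes\Fbar)$ modulo torsion is a filtered colimit of permutation modules for the Galois group of $\F_p$. Together they show that base change from $\F_p$ to $k$ is exact on torsion Artin--Tate spectra (section \ref{sec:fields}).

\begin{remark}
The preprint \cite{BH} is used only through the Hopkins--Morel equivalence. After inverting $p$, the theorem of Hoyois \cite{Hoyois} suffices throughout. We do not compute the rational term in theorem \ref{thm:main}; its vanishing for all $s>w$ is Beilinson's conjecture for fields of positive characteristic. We also make no claim about fields of characteristic zero.
\end{remark}

\section{The stable motivic homotopy category}

We fix notation and state the results that we use from the literature. From now on all fields have characteristic $p$, the letter $q$ denotes a power of $p$, and $\ell$ is any prime, possibly equal to $p$.

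\subsection{Conventions}

Let $\SH$ be the stable motivic $\infty$-category over $\F_p$. Let $S$ be a smooth $\F_p$-scheme or a cofiltered limit of smooth affine ones, such as a field. For $E\in\SH$ put
\[
\Gamma_w(S,E)=\map_{\SH(S)}(\Sigma^{0,w}\unit,E_S),\qquad\pi_{s,w}E(S)=\pi_s\Gamma_w(S,E).
\]
We omit $E$ when $E=\unit$. The functor $\Gamma_w$ preserves colimits in $E$ and takes the above limits of schemes to colimits. An object is \emph{built from} a class of objects if it lies in the closure of that class under colimits and extensions.

A spectrum is $m$-connective if its homotopy vanishes below degree $m$. An object $E\in\SH$ is $m$-connective if $\pi_{s,w}E(L)=0$ for $s-w<m$ and all fields $L$. This defines Morel's homotopy $t$-structure, whose heart consists of the homotopy modules. The sphere is connective and $\pi_{-n,-n}(L)=K_n^{MW}(L)$. These theorems of \cite{Morel} hold over finite fields by Hogadi and Kulkarni \cite{HK}. Recall that $K_n^{MW}(\F_q)=0$ for $n\geq2$, that $K_*^{MW}/\eta=K_*^M$, and that $K_*^{MW}(L)[\eta^{-1}]=W(L)[\eta^{\pm1}]$, where $W(L)$ is the Witt ring.

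Let $G_q$ be the Galois group of $\Fbar/\F_q$ and $\phi_q\in G_q$ the $q$th power map. There is a natural map
\begin{equation}\label{eq:descent}
\Gamma_w(\F_q,E)\to\Gamma_w^h(\F_q,E):=\fib\bigl(\phi_q-1\colon\Gamma_w(\Fbar,E)\to\Gamma_w(\Fbar,E)\bigr).
\end{equation}

\subsection{Motivic cohomology}\label{sec:cohomology}

We use the following facts about a field $L$.
\begin{enumerate}[(H1)]
\item For $b\geq0$, the complex $\Gamma_{-b}(L,H\Z/\ell^r)$ is the truncation in cohomological degrees $\leq b$ of the Galois cohomology of $L$. The coefficients are $\mu_{\ell^r}^{\otimes b}$ if $\ell\neq p$ \cite{Voevodsky}, and $W_r\Omega^b_{\log}[-b]$ if $\ell=p$ \cite{GL}. The cohomology in degree $b$ is $K_b^M(L)/\ell^r$. For $b<0$ the complex is zero. The groups $K_*^M(L)$ have no $p$-torsion \cite{GL}.
\item Let $L$ have transcendence degree $d$ over $\F_p$. Then these complexes have no cohomology above degree $d+1$, and none above degree $d$ if $L\supseteq\Fbar$.
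\item The unit $\unit\to H\Z$ is a rational equivalence in $\SH$ \cite[\S16]{CD}. The rational motivic cohomology of a finite field is $\Q$, in bidegree $(0,0)$.
\end{enumerate}

\begin{definition}
An object $E\in\SH$ has \emph{property} (BL) if \eqref{eq:descent} is a $w$-connective cover for all $q$ and $w$.
\end{definition}

Property (BL) is preserved by $\Sigma^{n,n}$, by sums and by filtered colimits.

\begin{lemma}\label{lem:BL}
Let $k$ be a finitely generated field and $f\colon\Spec k\to\Spec\F_p$ the structure map. Then $f_*f^*H\Z/\ell$ has property (BL).
\end{lemma}
\begin{proof}
By the Hochschild--Serre spectral sequence, the \'etale cohomology of $k_q$ with torsion coefficients is the fiber of $\phi_q-1$ on that of $k\otimes\Fbar$. Truncate in degrees $\leq-w$ and apply (H1).
\end{proof}

\subsection{Algebraic cobordism}

Write $M^n=\MGL^{\wedge n+1}$ for the terms of the cobar construction, and $\Mbar$ for the fiber of $\unit\to\MGL$.
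\begin{enumerate}[(M1)]
\item The Schubert cells give $\MGL$ a cell structure with finitely many cells $\Sigma^{2j,j}\unit$ for each $j\geq0$; see \cite[\S3]{RSO}. The cells with $j\leq1$ form $\unit/\eta$ \cite[\S3]{Hoyois}. Hence $\Mbar$ is built from spheres $\Sigma^{a,b}\unit$ with $a\geq1$, and there is a map $\Sigma^{1,1}\unit\to\Mbar$ lifting $\eta$ whose cofiber is $1$-connective.
\item If $a_i\in\pi_{2i,i}\MGL$ are the images of polynomial generators of the Lazard ring, then $\MGL/(a_1,a_2,\dots)\simeq H\Z$. This is due to Hopkins, Morel and Hoyois after inverting $p$ \cite{Hoyois}, and to Bachmann and Hopkins integrally \cite{BH}.
\item By (M2) and \cite{Spitzweck}, \cite[\S8]{Hoyois}, the map classifying the formal group laws identifies the $j$th slice of $M^n$ with $\Sigma^{2j,j}H\Z\otimes\pi_{2j}(\MU^{\wedge n+1})$. The effective cover $f_jM^n$ is $j$-connective. Thus only finitely many slices contribute to a given group $\pi_{s,w}(M^n/\ell)(L)$.
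\end{enumerate}

\section{A vanishing line and convergence}\label{sec:vanishing}

\begin{proposition}\label{prop:vanishing}
Let $L$ be a field of finite transcendence degree $d$ over $\F_p$. Then $\pi_{s,w}(\unit/\ell)(L)=0$ for all $s<-d-1$ and all $w$.
\end{proposition}

For $\ell\neq p$ this can be deduced from Levine's convergence theorem for the slice tower \cite{LevineConv}. We give a proof which also covers $\ell=p$. It uses Levine's idea of raising the Milnor--Witt degree by transfers, and his formula for the zeroth slice, applied as in Bachmann and Fasel \cite{BF}.

Call $E\in\SH$ \emph{good} if $\Gamma_w(L,E)$ is $(-d-1)$-connective for all $w$ and all $L$ as in the proposition. Good objects are closed under colimits, extensions and $\Sigma^{a,b}$ for $a\geq0$.

\begin{lemma}\label{lem:modeta}
The object $Z=\unit/(\ell,\eta)$ is good.
\end{lemma}
\begin{proof}
By (H2) and (M3), $\MGL/\ell$ is good. By (M1), so is each $\MGL\wedge\Mbar^{\wedge r}\wedge Z$. Hence the cofiber of $\Mbar^{\wedge r}\wedge Z\to Z$ is good for every $r$. It remains to show that this map is zero on a given $\pi_{s,w}$ when $r$ is large; the argument is standard, compare \cite{Mantovani}.

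Let $N$ be a homotopy module killed by $\eta$. By (M1), the restriction $[\Mbar\wedge N,N]\to[\Sigma^{1,1}N,N]$ is injective, so $\Mbar\wedge N\to N$ is null. The class of objects $E$ for which $\Mbar^{\wedge r}\wedge E\to E$ is null for some $r$ is closed under shifts and extensions. Since $\eta^2$ kills the homotopy modules of $Z$, this class contains the Postnikov section $\tau_{\leq s-w}Z$. Therefore $\Mbar^{\wedge r}\wedge Z\to Z\to\tau_{\leq s-w}Z$ is null for large $r$, as required.
\end{proof}

Let $k_0\subset\Fbar$ be the union of the extensions of $\F_p$ of odd degree, and let $\hD^n_L$ be the semilocalization of the algebraic simplex $\Delta^n_L$ at its vertices. Let $L$ be finitely generated over the infinite perfect field $k_0$. We use two results.
\begin{enumerate}[(S1)]
\item The realization $|\Gamma_0(\hD^\bullet_L,E)|$ is $\Gamma_0(L,s_0E)$, where $s_0E$ is the zeroth slice \cite[Theorems 7.1.1 and 9.0.3]{LevineCon}; see also \cite[\S4]{BF}.
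\item Homotopy modules have no higher cohomology on $\hD^n_L$ \cite{CHK}. Hence $\pi_i\Gamma_0(\hD^n_L,E)$ is the group of sections of the $i$th homotopy module of $E$.
\end{enumerate}

\begin{lemma}\label{lem:periodic}
Let $\calF$ be a homotopy module on which $\eta$ is invertible. Suppose that the map $\calF(\hD^1_L)\to\calF(L)$, $g\mapsto g(0)-g(1)$, is onto for every finitely generated extension $L$ of $k_0$. Then $\calF=0$.
\end{lemma}
\begin{proof}
We identify the graded components of $\calF$ using $\eta$. Then $\calF(L)$ is a $W(L)$-module. Write $I(L)\subset W(L)$ for the fundamental ideal. For a closed point $x$ of $\mathbb P^1_L$, a choice of uniformizer gives a residue $\partial_x\colon\calF(L(t))\to\calF(\kappa(x))$ and a $W(L)$-linear transfer
\[
\tr_x\colon\calF(\kappa(x))\cong H^1_x(\mathbb P^1_L,\calF)\to H^1(\mathbb P^1_L,\calF)\cong\calF(L).
\]
These satisfy $\sum_x\tr_x\partial_x=0$, and at a rational point $\tr_x$ is multiplication by a rank one form \cite[Chapters 4 and 5]{Morel}.

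Take $g\in\calF(\hD^1_L)$ and $u=t/(t-1)$, and apply the sum formula to $(\langle u\rangle-1)g$. Its residues at $0$ and $1$ are $g(0)$ and $g(1)$, up to rank one forms. At any other point $u$ is a unit, and the residue is $(\langle u(x)\rangle-1)\partial_xg$. Rank one forms, including $-1$, are congruent to $1$ modulo $I$. So $g(0)-g(1)$ is a sum of transfers of elements of $I\cdot\calF$, and the hypothesis gives
\[
\calF(L)=\sum_x\tr_x\bigl(I(\kappa(x))\,\calF(\kappa(x))\bigr).
\]
Consequently, if $I^{j+1}\calF$ vanishes on all finitely generated extensions of $k_0$ of transcendence degree $d$, then so does $I^j\calF$. For these fields $I^{d+2}=0$: they are $C_{d+1}$ fields, and $[L:L^2]\leq2^d$ when $p=2$. Descending induction on $j$ gives $\calF(L)=0$.

Finally, the trace form of an odd degree extension of $\F_p$ is a unit in $W(\F_p)$. So $\calF(L)\to\calF(L\otimes k_0)$ is injective for every field $L$, and $\calF=0$.
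\end{proof}

\begin{proof}[Proof of proposition \ref{prop:vanishing}]
Put $E_j=\Sigma^{j,j}\unit/\ell$. Multiplication by $\eta$ gives maps $E_{j+1}\to E_j$ with cofibers $\Sigma^{j,j}Z$. The limit $Y$ of this tower is the internal mapping object from $\unit[\eta^{-1}]$ to $\unit/\ell$, so $\eta$ is invertible on $Y$.

Let $S$ be smooth of dimension at most $e$. In the coniveau spectral sequence, a point $x$ of codimension $c$ contributes $\pi_{s+2c,w+c}Z(\kappa(x))$ to $\pi_{s,w}Z(S)$. By lemma \ref{lem:modeta}, $\Gamma_w(S,Z)$ is therefore $(-2e-1)$-connective. It follows that
\begin{equation}\label{eq:estimate}
\text{the cofiber of }\Gamma_w(S,Y)\to\Gamma_w(S,E_j)\text{ is $(j-2e-2)$-connective.}
\end{equation}
The bound is uniform in $S$, so it persists for cofiltered limits of such schemes. In particular $\pi_{s,w}Y(L)=\pi_{s,w}E_j(L)$ for large $j$, and $Y$ is connective. The cofiber of $E_j\to E_0$ is good, so it suffices to prove $Y=0$.

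Let $L$ be finitely generated over $k_0$, of transcendence degree $d$. The cofiber of $\Gamma_0(\hD^n_L,Y)\to\Gamma_0(\hD^n_L,E_j)$ is connective by (S2), and it is $(j-2d-2n-2)$-connective by \eqref{eq:estimate}. The connectivity of the realization of these cofibers therefore tends to infinity with $j$. For $j\geq1$ we have $s_0E_j=0$, so (S1) gives $|\Gamma_0(\hD^\bullet_L,Y)|=0$.

Suppose $Y\neq0$, and let $\calF$ be its lowest nonzero homotopy module. By (S2), the homotopy group of the last realization in that degree is the cokernel of $\calF(\hD^1_L)\to\calF(L)$. Lemma \ref{lem:periodic} now gives $\calF=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:convergence}
Let $L$ have finite transcendence degree $d$.
\begin{enumerate}[(a)]
\item If $E$ is built from objects $\Sigma^{a,b}X_+$ with $a\geq r$ and $X$ finite \'etale over $\F_p$, then $\Gamma_w(L,E/\ell)$ is $(r-d-1)$-connective.
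\item There is an equivalence $\Gamma_w(L)^\wedge_\ell\simeq\lim_\bullet\Gamma_w(L,M^\bullet)^\wedge_\ell$.
\end{enumerate}
\end{corollary}
\begin{proof}
Since $X_+$ is self-dual, $\Gamma_w(L,\Sigma^{a,b}X_+/\ell)=\Sigma^a\Gamma_{w-b}(L\times X,\unit/\ell)$. This proves (a). The fiber of $\unit\to\mathrm{Tot}_{r-1}M^\bullet$ is $\Mbar^{\wedge r}$, so (b) follows from (a) and (M1).
\end{proof}

\section{Stable stems over finite fields}

\subsection{The topological model}

Let $U^\bullet$ be the semicosimplicial spectrum with $U^n=\MU[p^{-1}]^{\wedge n+1}$, whose cofaces insert the unit. Omitting the codegeneracies does not change limits, and it makes $U^\bullet$ depend only on the unit map $\bbS\to\MU[p^{-1}]$.

Let $\psi=\psi^q$ be the ring endomorphism of $\MU[p^{-1}]$ classifying the orientation $q^{-1}[q](x)$. Since $\pi_1\MU=0$, it is a map under $\bbS$ in a unique way up to homotopy. It therefore acts on $U^\bullet$, and it multiplies $\pi_{2j}U^n$ by $q^j$.

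\begin{definition}\label{def:theta}
The endomorphism $\psi-q^w$ of $\tau_{\geq2w}U^\bullet$ is zero on $\pi_{2w}$. It therefore has a unique lift $\theta^\bullet\colon\tau_{\geq2w}U^\bullet\to\tau_{\geq2w+2}U^\bullet$. We write $\theta\colon F^w\to F^{w+1}$ for the limit of $\theta^\bullet$.
\end{definition}

Recall that $\Ext^{0,0}=\Z$, and that the other nonzero groups are finite and have the form $\Ext^{f,2j}$ with $1\leq f\leq j$. We have
\begin{equation}\label{eq:graded}
\pi_s(F^j/F^{j+1})=\Ext^{2j-s,2j}[p^{-1}].
\end{equation}
For $w\leq0$ we have $F^w=\bbS[p^{-1}]$, on which $\psi$ is the identity. For $w\geq1$ the spectrum $F^w$ is $w$-connective and has finite homotopy groups.

\begin{proposition}\label{prop:theta}
\begin{enumerate}[(a)]
\item For $w=0$, we have $\fib(\theta)\simeq(\bbS\vee\Sigma^{-1}\tau_{\geq1}\bbS)[p^{-1}]$.
\item For $w\neq0$, there is a map $\fib(\theta)\to\Sigma^{-1}\bbS/(q^{|w|}-1)$. It is an equivalence if $w<0$, and an isomorphism on $\pi_s$ for $s\geq2w-1$ if $w>0$.
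\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:graded}, $F^1=\tau_{\geq1}\bbS[p^{-1}]$. Every map $\bbS[p^{-1}]\to F^1$ is null, because $\pi_0F^1=0$. This proves (a).

For $w<0$, the map $\theta$ is $1-q^w$ on $\bbS[p^{-1}]$. For $w>0$, the maps $F^{w+1}\to F^w\to F^0$ give a map from $\fib(\theta)$ to the fiber of $1-q^w$ on $F^0$. Its cofiber is the fiber of a map $F^0/F^w\to F^0/F^{w+1}$. By \eqref{eq:graded}, this has no homotopy above degree $2w-2$.
\end{proof}

\subsection{The action of Frobenius}

Fix $\ell\neq p$ and write $\hG_w(E)=\Gamma_w(\Fbar,E)^\wedge_\ell$. The next proposition adds the Frobenius action to the comparison of \cite{GIKR}. A much more general statement about Galois actions is proved in \cite{BBX}. For a single automorphism a direct argument is available.

\begin{proposition}\label{prop:frobenius}
There is an equivalence $\hG_w(M^\bullet)\simeq(\tau_{\geq2w}U^\bullet)^\wedge_\ell$ of semicosimplicial spectra under which $\phi_q$ corresponds to $q^{-w}\psi$.
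\end{proposition}
\begin{proof}
By (H1), $\pi_*\hG_*(H\Z)=\Z_\ell[\tau]$, where $\tau$ has bidegree $(0,-1)$ and generates the Tate module of the roots of unity. Thus $\phi_q\tau=q\tau$. The slice spectral sequence of $M^n$ is concentrated in even stems, so
\begin{equation}\label{eq:coefficients}
\pi_*\hG_*(M^\bullet)=\pi_*(\MU^{\wedge\bullet+1})\otimes\Z_\ell[\tau],
\end{equation}
with $\pi_{2j}(\MU^{\wedge\bullet+1})$ in bidegree $(2j,j)$ and fixed by $\phi_q$. In the spectral sequence of corollary \ref{cor:convergence}(b) for weight $-1$, the only nonzero term in stems $\leq0$ is $\Z_\ell\tau$. Hence $\pi_0\hG_{-1}(\unit)=\Z_\ell\tau$, so $\tau$ lifts to the sphere and still satisfies $\phi_q\tau=q\tau$ there.

We first treat $w=0$. Put $A=\hG_0(\MGL)$. Let $\mu$ be the discrete group of $\ell$-power roots of unity in $\Fbar$. The inclusion of the constant group $\mu$ in $\Gm$ gives a multiplicative map $B\mu\to B\Gm$. Pull back the first Chern class along it. Since $B\mu$ is $\ell$-adically equivalent to $\C P^\infty$, we obtain a degree two class on $\C P^\infty$ with coefficients in $\hG_{-1}(\MGL)$. By Kummer theory it restricts to a generator on the bottom cell, which we may take to be $\tau$.

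By \eqref{eq:coefficients}, $\tau\colon A\to\hG_{-1}(\MGL)$ is an equivalence. Dividing by $\tau$ gives a complex orientation of $A$. Its formal group law is $\tau^{-1}F(\tau x,\tau y)$, where $F$ is the law of $\MGL$. Applying this construction to each factor of $M^n$, we see that
\[
\MU^{\wedge n+1}\to A^{\wedge n+1}\to\hG_0(M^n)
\]
sends $a\in\pi_{2j}$ to $a\tau^j$. By \eqref{eq:coefficients}, both maps are $\ell$-adic equivalences. The second is cosimplicial and $\phi_q$-equivariant, because $\hG_0$ is a lax symmetric monoidal functor to spectra with an automorphism.

Under $\MU^\wedge_\ell\simeq A$, the maps $\psi$ and $\phi_q$ both multiply $\pi_{2j}$ by $q^j$. A map $\MU\to\MU^\wedge_\ell$ is determined by its effect on homotopy groups, since the group of such maps injects into the group of maps to the rationalization. So $\psi$ and $\phi_q$ are homotopic. They are homotopic under $\bbS$ because $\pi_1A=0$. This proves the case $w=0$.

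For $w>0$, the map $\tau^w\colon\hG_w(M^\bullet)\to\hG_0(M^\bullet)$ is a $2w$-connective cover by \eqref{eq:coefficients}. It intertwines $q^w\phi_q$ with $\phi_q$. For $w<0$, use instead the equivalence $\tau^{-w}\colon\hG_0(M^\bullet)\to\hG_w(M^\bullet)$.
\end{proof}

\subsection{The stems of $\F_q$}

\begin{proposition}\label{prop:elladic}
For $\ell\neq p$, there is an equivalence $\Gamma_w(\F_q)^\wedge_\ell\simeq\fib(\theta)^\wedge_\ell$.
\end{proposition}
\begin{proof}
Consider the map \eqref{eq:descent} for $E=\Sigma^{2j,j}H\Z/\ell$, using (H1). If $j<w$, both sides vanish. If $j>w$, it is an equivalence of spectra with homotopy in degrees $2j-1$ and $2j$. If $j=w$, the source is $\Z/\ell$ in degree $2w$ and the cofiber is $\Z/\ell$ in degree $2w-1$.

By (M3), for $E=M^n/\ell$ the source of \eqref{eq:descent} is $2w$-connective and the cofiber is concentrated in degree $2w-1$. The same then holds for the $\ell$-completion of \eqref{eq:descent} with $E=M^n$. Hence
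\[
\Gamma_w(\F_q,M^\bullet)^\wedge_\ell\simeq\tau_{\geq2w}\fib\bigl(\phi_q-1\colon\hG_w(M^\bullet)\to\hG_w(M^\bullet)\bigr).
\]
By proposition \ref{prop:frobenius}, the fiber on the right is that of $\psi-q^w$ on $(\tau_{\geq2w}U^\bullet)^\wedge_\ell$. It receives a map from $\fib(\theta^\bullet)^\wedge_\ell$. The source of this map is $2w$-connective and its cofiber is concentrated in degree $2w-1$, so it is the same cover. Pass to limits using corollary \ref{cor:convergence}(b).
\end{proof}

\begin{proposition}[Bachmann--Hopkins]\label{prop:padic}
We have $\pi_s\Gamma_w(\F_q)^\wedge_p\cong\Ext^{2w-s,2w}\otimes\Z_p$.
\end{proposition}
\begin{proof}
By (H1), the mod $p$ motivic cohomology of $\F_q$ is $\Z/p$ in bidegree $(0,0)$. By (M3), the only homotopy group of $\Gamma_w(\F_q,M^\bullet)^\wedge_p$ is $\pi_{2w}(\MU^{\wedge\bullet+1})\otimes\Z_p$, in degree $2w$. Apply corollary \ref{cor:convergence}(b).
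\end{proof}

\begin{proposition}\label{prop:integral}
For $(s,w)\neq(0,0)$, the group $\pi_{s,w}(\F_q)$ is torsion and its $\ell$-primary part is $\pi_s\Gamma_w(\F_q)^\wedge_\ell$. It is finite, and it is zero if $s<-1$.
\end{proposition}
\begin{proof}
The group is torsion by (H3). The fiber of $\Gamma_w(\F_q)_{(\ell)}\to\Gamma_w(\F_q)^\wedge_\ell$ is rational, so it agrees with the fiber of the rationalized map. By propositions \ref{prop:theta}, \ref{prop:elladic} and \ref{prop:padic}, that map is $0\to0$ if $w\neq0$, and $\Q\to\Q_\ell$ in degree zero if $w=0$. Since $\pi_{s,0}(\F_q)=0$ for $s<0$, the first claim follows. The remaining claims hold for $\pi_s\fib(\theta)$ and for $\Ext^{2w-s,2w}$.
\end{proof}

\begin{remark}\label{rem:19}
For odd $q$, theorem \ref{thm:zero} gives
\[
\pi_{19,0}(\F_q)_{(2)}\cong\Z/8\oplus\Z/2\oplus\Z/8,\qquad\pi_{20,0}(\F_q)_{(2)}\cong\Z/8\oplus\Z/2\oplus\Z/2.
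\]
These are twice as large as the groups stated in \cite{WO} for $q\equiv1\bmod4$. The discrepancy arises in the last step of the calculation in \cite[\S7]{WO}, where the Adams differential $d_2(\tau^{11}[\tau g])$ is taken to be nonzero. It is shown there that $d_2\tau=d_2[\tau g]=0$ if $q\equiv1\bmod8$, and that $d_2\tau=uh_0^2$ and $d_2[\tau g]=uh_0h_2e_0$ if $q\equiv5\bmod8$. In the second case the two terms of the Leibniz rule cancel, because $h_0[\tau g]=\tau h_2e_0$. So $d_2(\tau^{11}[\tau g])=0$ in both cases.
\end{remark}

\section{Stable stems over fields of positive characteristic}\label{sec:fields}

In this section $k$ is a finitely generated field of transcendence degree $d$ over $\F_p$. We put $k_\infty=k\otimes_{\F_p}\Fbar$, which is a finite product of fields.

\subsection{Artin--Tate spectra}

Let $\calA\subset\SH$ be the full subcategory of finite sums of objects $\Sigma^{n,n}X_+$, with $n\in\Z$ and $X$ finite \'etale over $\F_p$. It is closed under duals and smash products. Let $\AT$ be the localizing subcategory it generates. An object of $\AT$ is zero if its homotopy groups over all finite fields vanish.

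By Morel's theorems, the mapping spectra in $\calA$ are connective and
\[
[\Sigma^{n,n}X_+,\Sigma^{n',n'}X'_+]=K^{MW}_{n'-n}(X\times X').
\]
The morphism given by a class $c$ is the composite of a transfer, multiplication by $c$, and a projection.

A set of compact generators with connective mapping spectra determines a $t$-structure \cite[Theorem 4.5.2]{Bondarko}. In our case $E\in\AT$ is connective, respectively coconnective, if $\pi_{s,w}E(\F_q)=0$ for all $q$ and all $s<w$, respectively $s>w$. The connective objects are those built from $\calA$. The heart $\AT^\heartsuit$ is the category of additive functors from $h\calA^{op}$ to abelian groups, where $h\calA$ is the homotopy category. From now on truncations of objects of $\AT$ refer to this $t$-structure, and $\Pi_mE$ denotes the $m$th homotopy object.

\begin{lemma}\label{lem:pi0}
If $E\in\AT$ is connective, then so is $\Gamma_0(k,E)$. Moreover,
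\[
\pi_0\Gamma_0\bigl(k,\Pi_{s-w}\Sigma^{-w,-w}\unit\bigr)\cong T_{s,w}(k).
\]
\end{lemma}
\begin{proof}
The first statement holds for objects of $\calA$, and hence in general. It implies that $N\mapsto\pi_0\Gamma_0(k,N)$ is right exact on $\AT^\heartsuit$, and this functor preserves sums. So the composition map
\[
\int^{B\in h\calA}[B,N]\otimes\pi_0\Gamma_0(k,B)\to\pi_0\Gamma_0(k,N)
\]
is an isomorphism, since it is one for the representable functors $N=\Pi_0B$. For $B=\Sigma^{n,n}(\Spec\F_q)_+$ we have $\pi_0\Gamma_0(k,B)=K_n^{MW}(k_q)$. For the stated $N$ we have $[B,N]=\pi_{s+n,w+n}(\F_q)$. The description of the morphisms of $h\calA$ turns the coend into definition \ref{def:T}.
\end{proof}

We will show that $\Gamma_0(k,N)$ has no higher homotopy when $N$ is torsion.

\subsection{Milnor $K$-theory as a Galois module}

All $G_p$-modules below are discrete. A permutation lattice is a module $\Z[J]$ for a finite $G_p$-set $J$.

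\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a torsion-free $G_p$-module with $H^1(G_q,\Lambda)=0$ for all $q$. Then $\Lambda$ is a filtered colimit of permutation lattices.
\end{lemma}
\begin{proof}
As in Lazard's theorem on flat modules, it suffices to factor every map from a finitely generated module $Q$ to $\Lambda$ through a permutation lattice. Replacing $Q$ by its image, we may assume that it is a lattice for a finite cyclic quotient of $G_p$.

Every lattice for a finite group fits in an exact sequence $0\to Q\to P\to Q'\to0$ with $P$ a permutation lattice and $Q'$ flasque \cite[\S1]{CS}. By the theorem of Endo and Miyata \cite{EM}, \cite[\S1]{CS}, a flasque lattice for a cyclic group is a summand of a permutation lattice. Shapiro's lemma and the hypothesis then give $\Ext^1_{G_p}(Q',\Lambda)=0$. Hence $Q\to\Lambda$ extends to $P$.
\end{proof}

\begin{proposition}\label{prop:permutation}
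For every $n$ and $\ell$, the module $V_n=K_n^M(k_\infty)/\ell$ is a filtered colimit of finite permutation modules $\F_\ell[J]$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the quotient of $K_n^M(k_\infty)$ by its torsion subgroup. There is no $p$-torsion, by (H1). For $\ell\neq p$, the $\ell$-primary torsion is a quotient of
\[
H^{n-1}(k_\infty;\Q_\ell/\Z_\ell(n))\cong K^M_{n-1}(k_\infty)\otimes\Q_\ell/\Z_\ell(1),
\]
so it is divisible. Hence $\Lambda/\ell=V_n$ for every $\ell$.

By lemma \ref{lem:BL}, the map $K_n^M(k_q)\to V_n^{G_q}$ is onto. So $\Lambda^{G_q}\to(\Lambda/\ell)^{G_q}$ is onto, which means that $H^1(G_q,\Lambda)$ has no $\ell$-torsion. This holds for all $\ell$, and $H^1(G_q,\Lambda)$ is a torsion group, so it vanishes. Apply lemma \ref{lem:lattice} and reduce modulo $\ell$.
\end{proof}

\subsection{Exactness of base change}

Write $H=H\Z/\ell$, which lies in $\AT$ by (M2). Let $f\colon\Spec k\to\Spec\F_p$ be the structure map and put $R=f_*f^*H$. We first filter $R$ by shifted permutation modules.

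The mapping spectrum of $H$-modules from $H\wedge X_+$ to $H\wedge X'_+$ is the discrete group $H^0(X\times X';\F_\ell)$, for $X$ and $X'$ finite \'etale. Hence the functor $\pi_{0,0}(-)(\Fbar)$ identifies the full subcategory of $H$-modules of the form $H\wedge X_+$ with the ordinary category of finite permutation modules over $\F_\ell$.

\begin{proposition}\label{prop:filtration}
There are cofiber sequences of $H$-modules $P_n\to R_n\to R_{n+1}$ for $0\leq n\leq d$ with the following properties: $R_0=R$; each $P_n$ is a filtered colimit of modules $\Sigma^{-n,-n}H\wedge X_+$; and $\pi_{**}R_{d+1}(\F_q)=0$ for all $q$.
\end{proposition}
\begin{proof}
Put $H_{**}=\pi_{**}H(\Fbar)$. This is $\F_\ell[\tau]$ if $\ell\neq p$ and $\F_p$ if $\ell=p$. By (H1), we have $\pi_{**}R(\Fbar)=\bigoplus_{a\geq0}V_a\otimes H_{**}$. Here $V_a$ lies in bidegree $(-a,-a)$, and $V_a\otimes H_{**}$ is the whole of the stem $-a$. We construct $R_n$ inductively so that
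\begin{enumerate}[(i)]
\item $R_n$ has property (BL), and
\item $\pi_{**}R_n(\Fbar)$ is the quotient $\bigoplus_{a\geq n}V_a\otimes H_{**}$ of $\pi_{**}R(\Fbar)$.
\end{enumerate}
For $n=0$, condition (i) is lemma \ref{lem:BL}.

Suppose $R_n$ is given. By (ii), the only homotopy group of $\Gamma_{-n}(\Fbar,R_n)$ is $V_n$, in degree $-n$. By (i), the only homotopy group of $\Gamma_{-n}(\F_q,R_n)$ is $V_n^{G_q}$, in the same degree. So the mapping spectrum of $H$-modules from $\Sigma^{-n,-n}H\wedge X_+$ to $R_n$ is discrete. The functor $\pi_{-n,-n}(-)(\Fbar)$ identifies it with $\Hom_{G_p}(\F_\ell[X(\Fbar)],V_n)$.

Since all these mapping spaces are discrete, the presentation of $V_n$ in proposition \ref{prop:permutation} lifts to a filtered diagram of $H$-modules over $R_n$. Let
\[
P_n=\colim_\alpha\Sigma^{-n,-n}H\wedge X_{\alpha+}\to R_n
\]
be its colimit, and let $R_{n+1}$ be the cofiber. We have $\pi_{**}P_n(\Fbar)=V_n\otimes H_{**}$. The map to $\pi_{**}R_n(\Fbar)$ is $H_{**}$-linear and is the identity on $V_n$. It is therefore an isomorphism onto the stem $-n$. This proves (ii) for $R_{n+1}$.

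It also shows that $P_n\to R_n$ is injective on the invariants and on the coinvariants of $\phi_q$ in each bidegree. Hence it is injective on $\pi_*\Gamma^h_w(\F_q,-)$. Now $P_n$ has property (BL), by lemma \ref{lem:BL} for finite fields, and so does $R_n$. Thus $P_n\to R_n$ is injective on $\pi_*\Gamma_w(\F_q,-)$ as well. Passing to cokernels proves (i) for $R_{n+1}$.

Finally, $V_a=0$ for $a>d$ by (H2). So (i) and (ii) give $\pi_{**}R_{d+1}(\F_q)=0$.
\end{proof}

\begin{lemma}\label{lem:killed}
If $N\in\AT^\heartsuit$ is killed by $\ell$ and $\eta$, then $\Gamma_0(k,N)$ is discrete.
\end{lemma}
\begin{proof}
The $H$-modules in $\AT$ are compactly generated by the objects $H\wedge B$ with $B\in\calA$, and these have connective mapping spectra. Their homotopy category is the quotient of $h\calA$ by $\ell$ and $\eta$, because $K_*^{MW}/(\ell,\eta)=K_*^M/\ell$. The heart of the resulting $t$-structure thus consists of the objects of $\AT^\heartsuit$ killed by $\ell$ and $\eta$. In particular $N$ admits an $H$-module structure.

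The projection formula $R\wedge_HN\simeq f_*f^*N$ holds, since both sides preserve colimits in $N$ and agree on the dualizable generators $H\wedge B$. Therefore
\[
\Gamma_0(k,N)\simeq\Gamma_0(\F_p,R\wedge_HN).
\]
Likewise $\Gamma_0(\F_p,R_{d+1}\wedge_HN)=0$, because this holds for $N=H\wedge B$. By proposition \ref{prop:filtration}, $\Gamma_0(k,N)$ is a finite iterated extension of the spectra
\[
\Gamma_0(\F_p,P_n\wedge_HN)=\colim_\alpha\map(\Sigma^{n,n}X_{\alpha+},N).
\]
These are discrete because $N$ lies in the heart.
\end{proof}

To remove the hypothesis on $\eta$ we need the vanishing line.

\begin{lemma}\label{lem:cells}
Let $E\in\AT$, and suppose that $\pi_{s,w}E(\F_q)=0$ for all $s<r$ and all $w$ and $q$. Then $\Gamma_0(k,E/\ell)$ is $(r-d-1)$-connective.
\end{lemma}
\begin{proof}
Choose a map $C\to E$ which is onto on homotopy groups over all finite fields, where $C$ is a sum of objects $\Sigma^{a,b}X_+$ with $a\geq r$. Its cofiber $E_1$ satisfies $\pi_{s,w}E_1(\F_q)\subseteq\pi_{s-1,w}C(\F_q)$. By proposition \ref{prop:integral}, the last group vanishes for $s<r$. So $E_1$ satisfies the same hypothesis as $E$.

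Iterating gives a sequence $E\to E_1\to E_2\to\cdots$ of maps which are zero on homotopy groups over finite fields. Its colimit is zero. Thus $E$ is the colimit of the fibers of $E\to E_i$, and so it is built from objects $\Sigma^{a,b}X_+$ with $a\geq r$. Apply corollary \ref{cor:convergence}(a).
\end{proof}

\begin{theorem}\label{thm:exact}
If $N\in\AT^\heartsuit$ takes values in torsion groups, then $\Gamma_0(k,N)$ is discrete. Consequently, if $E\in\AT$ is bounded below and all $\Pi_mE$ are torsion, then
\[
\pi_m\Gamma_0(k,E)\cong\pi_0\Gamma_0(k,\Pi_mE).
\]
\end{theorem}
\begin{proof}
The class of $N$ for which $\Gamma_0(k,N)$ is discrete is closed under extensions and filtered colimits. So we may assume $\ell N=0$. By lemma \ref{lem:killed}, the class also contains every such $N$ in which each element is killed by a power of $\eta$.

Fix $m>0$ and choose $r>m+d+2$. Let $N'\subseteq N$ be the subobject generated by the groups $\pi_{n,n}N(\F_q)$ for all $n\geq r$ and all $q$. The quotient $N/N'$ vanishes in bidegrees $(n,n)$ with $n\geq r$, so each of its elements is killed by a power of $\eta$. Hence $\pi_m\Gamma_0(k,N/N')=0$.

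Since $K_j^{MW}(\F_q)=0$ for $j\geq2$, a morphism of $h\calA$ lowers the degree $n$ of an element by at most one. Thus $\pi_{s,w}N'(\F_q)=0$ for $s<r-1$. As $\ell$ is zero on $N'$, the object $N'$ is a retract of $N'/\ell$. Lemma \ref{lem:cells} shows that $\Gamma_0(k,N')$ is $(r-d-2)$-connective, so $\pi_m\Gamma_0(k,N')=0$. It follows that $\pi_m\Gamma_0(k,N)=0$.

For the second statement, lemma \ref{lem:pi0} lets us replace $E$ by $\tau_{\leq m+1}E$. Now induct up its finite Postnikov tower.
\end{proof}

\subsection{The quotient by the torsion}

The last input is a weight argument; compare Kahn \cite{KahnFin}.

\begin{lemma}\label{lem:divisible}
If $s>w$, then $\pi_{s,w}(k)\otimes\Q/\Z=0$.
\end{lemma}
\begin{proof}
Let $x\in\pi_{s,w}(k)$ and fix $\ell$. It suffices to show that the image $\hat x$ of $x$ in $\pi_s\Gamma_w(k)^\wedge_\ell$ is torsion. Indeed, a nonzero multiple of $x$ is then divisible by every power of $\ell$, so $x\otimes\Q_\ell/\Z_\ell=0$.

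We first show that the image of $\hat x$ in $\pi_s\Gamma_w(k,H\Z)^\wedge_\ell$ is torsion. If $\ell=p$ or $w\geq0$, this group is zero by (H1). Otherwise put $a=-s$ and $b=-w$, so that $a<b$. The class $x$ is defined over a smooth $\F_p$-scheme $S$ with function field $k$. By the Beilinson--Lichtenbaum theorem \cite{Voevodsky},
\[
\pi_s\Gamma_w(S,H\Z)^\wedge_\ell\cong H^a_{\text{\'et}}(S;\Z_\ell(b)).
\]
The eigenvalues of the geometric Frobenius on $H^i(S_{\Fbar};\Q_\ell)$ have weight at most $2i$ \cite[\S3.3]{Deligne}. So $1$ is not an eigenvalue on $H^i(S_{\Fbar};\Q_\ell(b))$ for $i\leq a$. By the Hochschild--Serre sequence, the displayed group is finite.

A nonzero multiple of $\hat x$ therefore lifts to $\pi_s\Gamma_w(k,\Hbar)^\wedge_\ell$, where $\Hbar$ is the fiber of $\unit\to H\Z$. By (M1) and (M2), $\Hbar$ has a cell structure in which only finitely many cells $\Sigma^{i,j}\unit$ have $i$ below any given bound. Choose a finite stage $C\to\Hbar$ whose cofiber is built from cells with $i>s+d+1$. By corollary \ref{cor:convergence}(a), this map is onto on $\pi_s\Gamma_w(k,-)^\wedge_\ell$. It has finite order, because $C$ is compact and $\Hbar$ is rationally trivial by (H3). So $\pi_s\Gamma_w(k,\Hbar)^\wedge_\ell$ is torsion, and hence so is $\hat x$.
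\end{proof}

\begin{proposition}\label{prop:sequence}
For $s>w$, the map $T_{s,w}(k)\to\pi_{s,w}(k)$ is an isomorphism onto the torsion subgroup, and its cokernel is $H^{-s}(k;\Q(-w))$.
\end{proposition}
\begin{proof}
Put $E=\Sigma^{-w,-w}\unit$, so that $\pi_m\Gamma_0(k,E)=\pi_{w+m,w}(k)$. Consider the cofiber sequence $\tau_{\geq1}E\to E\to\Pi_0E$, and write $C_m=\pi_m\Gamma_0(k,\Pi_0E)$. By (H3), the homotopy objects of $\tau_{\geq1}E$ are torsion. Theorem \ref{thm:exact} and lemma \ref{lem:pi0} therefore give, for $m\geq1$, an exact sequence
\begin{equation}\label{eq:long}
\pi_{w+m+1,w}(k)\to C_{m+1}\to T_{w+m,w}(k)\to\pi_{w+m,w}(k)\to C_m.
\end{equation}
The group $T_{w+m,w}(k)$ is torsion, and the last map is a rational isomorphism.

The object $(\Pi_0E)/\ell$ has torsion homotopy objects, concentrated in degrees $0$ and $1$. By theorem \ref{thm:exact}, $\Gamma_0(k,(\Pi_0E)/\ell)$ has no homotopy above degree $1$. This holds for all $\ell$, so $C_m$ is torsion-free for $m\geq1$. Thus $C_m$ embeds in $\pi_{w+m,w}(k)\otimes\Q$.

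By lemma \ref{lem:divisible}, the group $\pi_{w+m,w}(k)$ maps onto its rationalization. So for every $m\geq1$ it maps onto $C_m$, and $C_m=\pi_{w+m,w}(k)\otimes\Q$. The sequence \eqref{eq:long} now breaks into short exact sequences. Take $m=s-w$, and use (H3) to identify $C_m$ with $H^{-s}(k;\Q(-w))$.
\end{proof}

\end{document}
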